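\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\co}{\mathcal O}
\newcommand{\ci}{\mathcal I}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\sEnd}{\mathcal E\mathit{nd}\,}
\newcommand{\sExt}{\mathcal E\mathit{xt}}
\newcommand{\sHom}{\mathcal H\mathit{om}}
\newcommand{\lr}{\longrightarrow}

\title[Dimension of the moduli of rank two bundles on $\PP^3$]
{The Dimension of the Moduli Space of Stable Rank Two Bundles on $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

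\begin{document}

\begin{abstract}
Let $M(c_1,n)$ be the moduli scheme of stable rank two vector bundles on
$\PP^3$ with Chern classes $c_1\in\{0,-1\}$ and $c_2=n$, over an algebraically
closed field of characteristic zero. We determine its dimension for all
large $n$. For $k\gg0$ the schemes $M(0,2k-1)$, $M(0,2k)$ and $M(-1,2k)$ have
dimensions $3k^2+4k+1$, $3k^2+4k+8$ and $3k^2+7k+2$. In particular the
components found by Ellingsrud--Str{\o}mme and by Ein are the largest ones.
The main step is the bound $h^1(\sEnd E)\le\frac34n^2+O(n)$, valid for every
stable $E$. This bound is false in characteristic two.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

We bound the number of moduli of a stable rank two bundle $E$ on $\PP^3$ with
two classical tools. One is restriction of cohomology to a general plane and a
general line, which underlies the spectrum of Barth and Elencwajg \cite{BE} and
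Hartshorne \cite{H80}, \cite{H82}. We apply it mainly to $\sEnd E$. The other
is Hartshorne's reduction step along an unstable plane \cite[\S9]{H80}. Monads
are not used.

The ground field is algebraically closed of characteristic zero. Stability
means slope stability. We write $\co=\co_{\PP^3}$ and $G_Y=G\otimes\co_Y$, and
$\hom$, $\ext^i$ are the dimensions of $\Hom$, $\Ext^i$. A \emph{form} is a
nonzero homogeneous polynomial. We put $x_+=\max(x,0)$. All constants implied
by the symbol $O(\ )$ are absolute.

A rank two reflexive sheaf $G$ on $\PP^3$ is \emph{normalized} if $c_1(G)$ is
$0$ or $-1$. It is then stable exactly when $H^0(G)=0$. We use the following
facts about such sheaves, all of which are in \cite[\S\S1--4]{H80} and
\cite[Ch.\,II]{OSS}.
\begin{enumerate}
\item[(a)] $G$ is locally free off a finite set and has homological dimension
at most one. Its restriction to any plane is torsion free, and $c_3(G)$ is the
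length of $\sExt^1(G,\co)$.
\item[(b)] (Riemann--Roch) One has
$\sum(-1)^i\ext^i(G,G)=4-8c_2+2c_1^2$ and
$$
\chi(G(i))=\chi(\co(i))+\chi(\co(i+c_1))-(i+2+c_1/2)c_2+c_3/2 .
$$
\item[(c)] If $G$ is semistable, so is its restriction to a general plane
(Barth, Maruyama). If $G$ is stable, then $c_2>0$. A normalized semistable
sheaf of rank two on $\PP^2$ or $\PP^3$ restricts to $\co_L\oplus\co_L(c_1)$
on a general line $L$ (Grauert--M\"ulich).
\item[(d)] If $H^0(G(-1))=0$, a nonzero section of $G$ has cokernel
$\ci_Y(c_1)$, where $Y$ is empty or a Cohen--Macaulay curve, and $\deg Y=c_2$.
\end{enumerate}
By (c) and (d), every normalized $G$ with $H^0(G(-1))=0$ has generic splitting
type $(0,c_1)$.

\subsection{The Problem:}\label{ss:problem}
Let $M(c_1,n)$ be the moduli scheme of stable rank two bundles on $\PP^3$ with
$c_1\in\{0,-1\}$ and $c_2=n$. When $c_1=-1$, the integer $n$ is even. The study
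of these schemes goes back to Barth \cite{B} and Hartshorne \cite{H78},
\cite{H79}. Deformation theory shows that every component has dimension at
least $8n-3+2c_1$, and Barth and Hulek \cite{BH} found families exceeding this
number. So one asks:
\begin{enumerate}
\item[(a)] What is the dimension of $M(c_1,n)$?
\item[(b)] How large can its tangent spaces $H^1(\sEnd E)$ be?
\end{enumerate}

The largest examples on record are components of $M(0,2k-1)$ of dimension
$3k^2+4k+1$, due to Ellingsrud and Str{\o}mme, and components of $M(-1,2k)$ of
dimension $3k^2+7k+2$, due to Ein. Both are treated in \cite{Ein}. These
dimensions grow like $\frac34n^2$.

In the other direction, Rao used the Frobenius map to prove the upper bound
$n^2+4n+1$ in characteristic two \cite[Corollary\,2.8]{Rao}. He deduced a
bound of order $n^2$ in characteristic zero for those components which contain
a bundle with semistable reduction modulo $2$ \cite[Theorem\,3.8]{Rao}. He
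pointed out the discrepancy with $\frac34n^2$ and suggested that his bound was
too coarse \cite[Remarks\,2.9]{Rao}. Restriction to a plane gives a quadratic
bound for all components, but with a worse constant. We know of no earlier
upper bound with the correct leading term.

We answer (b) up to $O(n)$, and we answer (a) exactly for all large $n$. See
Theorem\,\ref{thm:tangent} and Theorem\,\ref{thm:dim}.

\section{The Main Results}\label{s:results}

From now on $E$ is a stable rank two bundle on $\PP^3$ with $c_1=-\ep$,
$\ep\in\{0,1\}$, and $c_2=n$. Let $F=(S^2E)(\ep)$ be the bundle of trace free
endomorphisms of $E$. It is self-dual, $c_2(F)=4n-\ep$, and
\begin{equation}\label{eq:h1h2}
h^1(\sEnd E)=h^2(F)+8n-3-2\ep .
\end{equation}

\subsection{Unstable planes:}\label{ss:planes}
Let $G$ be a rank two reflexive sheaf and $H$ a plane. If $G_H$ is not
semistable, we call $H$ \emph{unstable}. The Harder--Narasimhan filtration then
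reads
\begin{equation}\label{eq:HN}
0\lr\ci_Z(c)\lr G_H\lr\ci_W(b)\lr0,\qquad c>b,\quad b+c=c_1(G),
\end{equation}
where $\ci_Z,\ci_W\subset\co_H$ are the ideals of finite subschemes of $H$.
The \emph{gap} of $G$ along $H$ is $\gamma_H(G)=c-b$. If $G_H$ is semistable we
put $\gamma_H(G)=0$. A nonzero map $G\to\co_H(t)$ forces
$\gamma_H(G)\ge c_1(G)-2t$.

The \emph{reduction} of $G$ along an unstable plane $H$ is the kernel $G'$ of
$G\to\ci_W(b)$ \cite[\S9]{H80}. It is reflexive, with
\begin{equation}\label{eq:chern}
c_1(G')=c_1(G)-1,\qquad c_2(G')=c_2(G)-c,
\end{equation}
and there are exact sequences
\begin{equation}\label{eq:red}
0\to G(-1)\to G'\to\ci_Z(c)\to0,\qquad
0\to\ci_W(b-1)\to G'_H\to\ci_Z(c)\to0 .
\end{equation}
For $G=E$ the scheme $Z$ is empty, $\gamma_H(E)=2c+\ep$, and $W$ is the zero
scheme of a section of $E_H(-c)$. So $W$ is a local complete intersection of
length $n+c^2+\ep c$.

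One always has $\gamma_H(E)\le n-1$ (see Proposition\,\ref{prop:red}). The
\emph{defect} of $E$ is
$$
u(E)=n-1-\max_H\gamma_H(E).
$$
Thus $0\le u(E)<n$.

\subsection{Tangent spaces and dimension:}\label{ss:theorems}

\begin{thm}\label{thm:tangent}
There is an absolute constant $C$ such that every normalized stable rank two
bundle $E$ on $\PP^3$ with $c_2(E)=n$ satisfies
$$
h^1(\sEnd E)\le\tfrac34n^2-\tfrac1{18}u(E)^2+Cn .
$$
\end{thm}

The middle term shows that a bundle with nearly $\frac34n^2$ moduli has a plane
with nearly maximal gap. Such bundles can be counted, and the outcome is our
main theorem.

\begin{thm}\label{thm:dim}
For all sufficiently large $k$:
\begin{enumerate}
\item[(a)] $\dim M(0,2k-1)=3k^2+4k+1$;
\item[(b)] $\dim M(0,2k)=3k^2+4k+8$;
\item[(c)] $\dim M(-1,2k)=3k^2+7k+2$.
\end{enumerate}
In cases \emph{(a)} and \emph{(c)} exactly one irreducible component has this
dimension.
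\end{thm}

\begin{rem}
Some lower bound on $k$ is needed. For $k=2$ the formula in (b) gives $28$,
whereas every component of $M(0,4)$ has dimension at least $29$. We have not
computed $C$, nor the value of $k$ from which Theorem\,\ref{thm:dim} holds.
\end{rem}

\begin{rem}\label{rmk:two}
In characteristic two, for $c_1=0$, one has
$$
h^2(\sEnd E)=h^1(E(-2))+6h^1(E(-3))+h^1(E(-4))
$$
by \cite[Corollary\,2.3]{Rao}. The bundles of subsection\,\ref{ss:construct}
with $K$ trivial exist in every characteristic, and for them the right side is
at least $n^2-O(n)$. So Theorem\,\ref{thm:tangent} fails in characteristic two.
The saving from $n^2$ to $\frac34n^2$ comes from the factor $2$ in
\eqref{eq:leibniz}.
\end{rem}

\section{Main Ideas}\label{s:ideas}

By \eqref{eq:h1h2} and Serre duality we must bound $h^1(F(-4))$. A class in
$H^1(F(-j))$ with $j$ large turns out to be a principal part along a surface.
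We cut this surface by a general line. The result is a finite scheme, on which
the principal part can be read off. If the surface has degree at least three,
this forces the second differences of $j\mapsto h^1(F(-j))$ to be at least
three, and the cohomology is then small. What remains are principal parts along
a quadric, and these we estimate directly.

\subsection{Principal parts:}\label{ss:pp}

\begin{defn}
A reflexive sheaf $G$ on $\PP^3$ of rank at most three is \emph{balanced} if
its restriction to a general line is a sum of line bundles of degrees in
$\{-1,0,1\}$.
\end{defn}

The bundles $E$ and $F$ are balanced. So is any normalized rank two reflexive
sheaf $G$ with $H^0(G(-1))=0$. For balanced $G$ put
$$
D_j=\Ext^1(G,\co(-j)),\qquad d(j)=d_G(j)=\dim D_j=h^2(G(j-4)).
$$
Then $D_j=0$ for $j\gg0$. A form $f$ of degree $e$ maps $D_j$ to $D_{j-e}$. If
$\Sigma$ is the surface $f=0$, we have an exact sequence
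\begin{equation}\label{eq:pp}
\Hom(G,\co(e-j))\lr\Hom(G,\co_\Sigma(e-j))
\overset{\partial}{\lr}D_j\overset{f}{\lr}D_{j-e},
\end{equation}
whose first term vanishes for $j\ge e+2$. The classes $\partial\sigma$ are the
principal parts along $\Sigma$.

For $\delta\in\{1,2,3\}$ let $r_\delta(G)$ be the least integer $r\ge2$ such
that, for each $j>r$, some form of degree less than $\delta$ annihilates all
of $D_j$. For $\delta=1$ the condition says that $D_j=0$.

\subsection{Three key propositions:}\label{ss:key}
We state these now and prove them in sections \ref{s:growth}, \ref{s:reduction}
and \ref{s:quadrics}, after deducing Theorem\,\ref{thm:tangent} from them.

\begin{prop}\label{prop:growth}\emph{(Growth)}
Let $G$ be balanced, and let $\mu\ge1$ satisfy $d(2)-d(3)\le\mu$.
\begin{enumerate}
\item[(a)] For $r=r_\delta(G)$ we have $\delta r\le\mu+O(1)$ and
$$
d(j)\le d(r+1)+\mu(r-j)-\tfrac\delta2(r^2-j^2)+O(\mu)\qquad(2\le j\le r).
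$$
\item[(b)] One may take $\mu=2n+O(1)$ for $G=F$, and $\mu=n/2+O(1)$ for $G=E$.
One may take $\mu=c_2(G)+1$ if $G$ is normalized of rank two and
$H^0(G(-1))=0$.
\end{enumerate}
\end{prop}

For $\delta=1$ and $r=r_1(G)$, the inequality in (a) reads
\begin{equation}\label{eq:delta1}
d(j)\le\tfrac12(\mu-j)^2-\tfrac12(\mu-r)^2+O(\mu)\qquad(2\le j\le r).
\end{equation}

\begin{prop}\label{prop:red}\emph{(Reduction)}
Let $H$ be an unstable plane of $E$, with $c$ as in \eqref{eq:HN}. Let $E'$ be
the reduction, and put $v=n-1-\gamma_H(E)$ and $m=n-c-\ep$. Then $G=E'(\ep)$ is
normalized and semistable, $c_2(G)=m$, and
$$
h^1(G(i))\le\frac{nv}2\quad\text{for all }i,\qquad
h^2(G(-1))\ge\binom m2-\frac{nv}2 .
$$
In particular $v\ge0$.
\end{prop}

\begin{prop}\label{prop:quadric}\emph{(Quadrics)}
Let $\Sigma$ be any surface of degree two, and let
$1\le l\le\frac23n+O(1)$. Then
$$
h^0(F_\Sigma(-l))\le
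\tfrac12(n-l)^2+(\tfrac n2-l)^2-\tfrac1{18}u(E)^2+O(n).
$$
\end{prop}

\subsection{Proof of Theorem\,\ref{thm:tangent}:}
Let $r=r_3(F)$ and $l=r-1$. By Proposition\,\ref{prop:growth} we have
$1\le l\le\frac23n+O(1)$. Some quadratic form annihilates $D_{r+1}$. If
$\Sigma$ is its zero scheme, \eqref{eq:pp} gives
$d(r+1)\le h^0(F_\Sigma(-l))$. The function $d$ is non-increasing for $j\ge2$
(see \eqref{eq:nu}). So Proposition\,\ref{prop:growth} gives
$$
h^2(F)=d(4)\le d(2)\le h^0(F_\Sigma(-l))+2nl-\tfrac32l^2+O(n).
$$
Now apply Proposition\,\ref{prop:quadric}, equation \eqref{eq:h1h2}, and the
identity
$$
\tfrac12(n-l)^2+(\tfrac n2-l)^2+2nl-\tfrac32l^2=\tfrac34n^2 .
$$
This proves the theorem.\qed

\section{Growth of cohomology}\label{s:growth}

In this section $G$ is balanced.

\subsection{Restriction to a flag:}\label{ss:flag}
Let $L\subset\Pi$ be a general line in a general plane. Then $G$ is locally
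free near $\Pi$, and
\begin{equation}\label{eq:vanish}
\Hom(G,\co_Y(-j))=0\qquad(j\ge2,\quad Y=L,\ \Pi,\ \PP^3).
\end{equation}
Let $N_j\subset H^1(G_\Pi^\vee(-j))$ and $W_j\subset H^1(G_L^\vee(-j))$ be the
images of $D_j$, and let $\nu(j)$ and $w(j)$ be their dimensions. The spaces
$N_j$ are the ones from which the spectrum is built in \cite[\S7]{H80}.

Let $j\ge2$. By \eqref{eq:vanish}, an equation $h$ of $\Pi$ gives an exact
sequence $0\to D_{j+1}\to D_j\to N_j\to0$. Likewise an equation of $L$ in $\Pi$
maps $N_{j+1}$ injectively into the kernel of $N_j\to W_j$. Hence
\begin{equation}\label{eq:nu}
\nu(j)=d(j)-d(j+1),\qquad \nu(j)-\nu(j+1)\ge w(j)\qquad(j\ge2).
\end{equation}
In particular, for $j\ge2$ the function $\nu$ is non-increasing and independent
of the flag.

The next lemma is a form of Macaulay's growth bound in two variables.

\begin{lem}\label{lem:macaulay}
$w(j)\ge\min\{w(j+1),\,j-2\}$.
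\end{lem}

\begin{proof}
Put $p=w(j)$ and suppose $w(j+1)>p$. Let $y,z$ be coordinates on $L$. Consider
the linear map $W_{j+1}^{\oplus(p+1)}\to W_j^{\oplus(p+2)}$ given by
$$
(\xi_0,\dots,\xi_p)\longmapsto
(y\xi_0,\ y\xi_1-z\xi_0,\ \dots,\ y\xi_p-z\xi_{p-1},\ z\xi_p).
$$
It has a nonzero kernel, because $(p+1)^2>p(p+2)$. Let $\xi_i$ be the first
nonzero entry of a nonzero element of the kernel. Then $y\xi_i=0$ and
$z^{p-i+1}\xi_i=y^{p-i}z\xi_p=0$.

Now $G_L^\vee$ is a sum of sheaves $\co_L(a)$ with $a\le1$. The kernel of $y$
on $H^1(\co_L(a-j-1))$ is spanned by the class $y^{-1}z^{-(j-a)}$. This class
is killed by $z^{p+1}$ only if $p+1\ge j-a$. Hence $p\ge j-2$.
\end{proof}

\subsection{The surface carrying a class:}\label{ss:support}

\begin{lem}\label{lem:gcd}
If the forms $f$ and $g$ annihilate $\tau\in D_r$, and $\deg f+\deg g\le r-2$,
then $\gcd(f,g)$ annihilates $\tau$.
\end{lem}

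\begin{proof}
Replace $\tau$ by $\gcd(f,g)\tau$, and divide $f$ and $g$ by $\gcd(f,g)$. The
hypotheses persist. So we may assume that $f$ and $g$ are coprime, and we must
show that $\tau=0$. Write $\tau=\partial\sigma$ as in \eqref{eq:pp}. Then
$\partial(g\sigma)=0$, so $g\sigma=0$ by \eqref{eq:vanish}. Since $g$ is a
nonzerodivisor on $\co_\Sigma$, we get $\sigma=0$.
\end{proof}

\begin{lem}\label{lem:single}
Let $r\ge8$ and $\delta\le3$. If each element of $D_r$ is annihilated by some
form of degree less than $\delta$, then a single such form annihilates $D_r$.
\end{lem}

\begin{proof}
Choose $\tau\in D_r$ for which the least degree $e$ of an annihilating form is
as large as possible, and let $f$ be such a form. Let $\tau'\in D_r$ be
annihilated by $f'$, with $\deg f'\le e\le2$. Each element of the span of
$\tau$ and $\tau'$ is annihilated by $ff'$ and by some form of degree at most
$e$. By Lemma\,\ref{lem:gcd} it is annihilated by a divisor of $ff'$ of degree
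at most $e$.

Up to scalars there are finitely many such divisors. As the field is infinite,
one of them, say $g$, annihilates the whole span. Then $\gcd(f,g)$ annihilates
$\tau$, so $g$ is proportional to $f$. Thus $f\tau'=0$.
\end{proof}

\begin{lem}\label{lem:slice}
Let $\tau\in D_r$, and suppose that the least degree $e$ of a form annihilating
$\tau$ satisfies $\delta\le e\le r-4$, where $1\le\delta\le3$. Then
$w(r-\delta+1)\ge\delta$ for a general flag.
\end{lem}

\begin{proof}
Let $f$ be an annihilating form of degree $e$, and write $\tau=\partial\sigma$
with $\sigma:G\to\co_\Sigma(e-r)$. We claim that $\sigma$ is surjective at
every generic point of $\Sigma$. Suppose this fails at the point given by an
irreducible factor $f_1$ of $f$. Then $(f/f_1)\sigma$ vanishes at all generic
points of $\Sigma$. It is therefore zero, since $\Sigma$ has no embedded
points. So $f/f_1$ annihilates $\tau$, against the choice of $e$.

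A general line $L$ thus meets $\Sigma$ in a finite scheme $\Gamma$ of length
$e$ along which $\sigma$ is surjective. The sequence
$0\to\co(-e)\to\co\to\co_\Sigma\to0$ stays exact on $L$. So $\partial$ commutes
with restriction to $L$, and $\tau|_L$ is the boundary of
$\sigma|_\Gamma:G_L\to\co_\Gamma(e-r)$.

Let $g\in H^0(\co_L(\delta-1))$ annihilate $\tau|_L$. Then $g\sigma|_\Gamma$
lifts to a map $G_L\to\co_L(e+\delta-1-r)$, and such a map is zero by
\eqref{eq:vanish}. Since $\sigma|_\Gamma$ is surjective, $g$ vanishes on
$\Gamma$. As $\delta-1<e$, we get $g=0$. So the multiples of $\tau|_L$ span a
subspace of $W_{r-\delta+1}$ of dimension $\delta$.
\end{proof}

\subsection{Proof of Proposition\,\ref{prop:growth}:}
(a) By \eqref{eq:nu} we have $\nu(i)\le\mu$ for $i\ge2$, and
\begin{equation}\label{eq:sum}
d(j)=d(r+1)+\nu(j)+\dots+\nu(r).
\end{equation}
Let $e_0\ge0$ be the least integer with $(e_0+2)(e_0+3)>6\mu$. If $r<e_0+8$,
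then $r^2=O(\mu)$. Hence $\delta r\le\mu+O(1)$, and the second assertion
follows from \eqref{eq:sum}.

Assume then that $r\ge e_0+8$. By the definition of $r$ and
Lemma\,\ref{lem:single}, there is a class $\tau\in D_r$ which no form of degree
less than $\delta$ annihilates. The subspace $h^{e_0+1}D_{r+1}$ of $D_{r-e_0}$
has codimension at most $(e_0+1)\mu<\binom{e_0+3}3$. So it contains $g\tau$ for
some form $g$ of degree $e_0$. But $D_{r+1}$ is annihilated by a form of degree
at most two. Hence $\tau$ is annihilated by a form of degree at most
$e_0+2\le r-4$.

Lemma\,\ref{lem:slice} now gives $w(r-\delta+1)\ge\delta$. By
Lemma\,\ref{lem:macaulay}, $w(i)\ge\delta$ for $5\le i\le r-2$. By
\eqref{eq:nu},
$$
0\le\nu(i)\le\mu-\delta(i-6)\qquad(2\le i\le r).
$$
Taking $i=r$ gives the first assertion. Substituting in \eqref{eq:sum} gives
the second.

(b) Suppose first that $G$ is $F$, or that $G=E$ and $\ep=0$. Then $G$ is a
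self-dual bundle, and Serre duality and Riemann--Roch give
$$
d(1)-d(3)=h^1(G(-1))-h^2(G(-1))=c_2(G).
$$
For $j=1$, the two maps used to prove \eqref{eq:nu} have kernels of dimension
at most $\hom(G,\co_\Pi(-1))$ and $\hom(G,\co_L(-1))$. Both numbers are at most
$3$. Therefore $d(1)-d(2)\ge\nu(2)-6$, and $2\nu(2)\le c_2(G)+6$.

If $G=E$ and $\ep=1$, then $d(2)-d(3)=h^1(E(-1))-h^2(E(-1))=n/2$.

In the last case $G$ has generic splitting type $(0,c_1)$. So $G_\Pi(-1)$ has
no $H^0$ and no $H^2$, and
$\nu(2)\le h^1(G_\Pi^\vee(-2))=h^1(G_\Pi(-1))=c_2(G)$.\qed

\section{The reduction step}\label{s:reduction}

\subsection{Bundles on a plane:}
The following argument of Castelnuovo is standard.

\begin{lem}\label{lem:cast}
Let $V$ be a vector bundle on $\PP^2$, and $L$ a line such that $V_L(j_0)$ is
globally generated. Then $h^1(V(j))\le(h^1(V(j-1))-1)_+$ for $j\ge j_0$.
\end{lem}

\begin{proof}
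The map $H^1(V(j-1))\to H^1(V(j))$ is onto. If it is also injective, then
$H^0(V(j))\to H^0(V_L(j))$ is onto, and the same then holds in all higher
twists. So $h^1(V(i))$ is constant for $i\ge j-1$, and hence is zero.
\end{proof}

\subsection{Proof of Proposition\,\ref{prop:red}:}
The estimate is the analogue for sheaves of the bound of Martin-Deschamps and
Perrin for curves \cite{MDP}. It contains the bounds on $c_3$ for semistable
sheaves in \cite[Theorem\,8.2]{H80}.

By \eqref{eq:chern}, $c_1(G)=\ep-1$ and $c_2(G)=m$. Since $H^0(E')=0$, the
sheaf $G$ is semistable. Let $\Pi$ be a general plane, and put
$a(j)=h^1(G_\Pi(j))$. If $c_1(G)=0$, then $a(-1)=m$ and Lemma\,\ref{lem:cast}
applies with $j_0=0$. If $c_1(G)=-1$, then $G_\Pi$ is stable, $a(0)=m-1$, and
the lemma applies with $j_0=1$. In both cases $\sum_{j\ge0}a(j)\le\binom m2$.

For $j\ge0$ we have an exact sequence
$$
H^1(G(j-1))\to H^1(G(j))\to H^1(G_\Pi(j))\to H^2(G(j-1))\to H^2(G(j))\to0 .
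$$
The cokernel of its first map has dimension $a(j)-h^2(G(j-1))+h^2(G(j))$.
Summing these nonnegative numbers over all $j\ge0$, we find for $i\ge-1$ that
$$
h^1(G(i))\le h^1(G(-1))+\binom m2-h^2(G(-1))=\binom m2-\chi(G(-1)).
$$
The same bound holds for $i<-1$, because $H^1(G(i))$ then injects into
$H^1(G(-1))$.

It remains to compute the right side. Since
$\sExt^1(E',\co)\cong\sExt^2(\ci_W(b),\co)\cong\sExt^3(\co_W,\co)$, the class
$c_3(G)$ is the length $n+c^2+\ep c$ of $W$. By Riemann--Roch,
$$
\binom m2-\chi(G(-1))=\frac{m(m+\ep)-c_3(G)}2
=\frac{n(n-1-2c-\ep)}2=\frac{nv}2 .
$$
Finally $h^2(G(-1))\ge\chi(G(-1))$, because $H^0(G(-1))=0$.\qed

\section{Endomorphisms along a quadric}\label{s:quadrics}

\subsection{Sections of $E$ on a quadric:}

\begin{lem}\label{lem:conic}
Let $\Sigma$ be a surface of degree two and $\Pi$ a general plane. The image of
$H^0(E_\Sigma)\to H^0(E_{\Sigma\cap\Pi})$ has dimension at most $n/2+O(1)$.
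\end{lem}

\begin{proof}
The boundary map $H^0(E_{\Sigma\cap\Pi})\to H^1(E_\Pi(-2))$ has a kernel of
dimension at most $h^0(E_\Pi)\le2$. It takes the image in question into the
image of $H^1(E(-2))$. The latter is the space $N_{2+\ep}$ attached to $G=E$,
and $\nu(2+\ep)\le\nu(2)\le n/2+O(1)$.
\end{proof}

\begin{lem}\label{lem:twoplanes}
For distinct planes $H_1$ and $H_2$ we have
$\gamma_{H_1}(E)+\gamma_{H_2}(E)\le n+O(1)$.
\end{lem}

\begin{proof}
By Proposition\,\ref{prop:red} we may assume that both planes are unstable. Let
$\co_{H_i}(a_i)\subset E_{H_i}$ be the destabilizing subsheaves, so that
$\gamma_{H_i}(E)=2a_i+\ep$. For $\Sigma=H_1\cup H_2$ we have
$$
\co_{H_1}(a_1-1)\oplus\co_{H_2}(a_2-1)\subset
E_{H_1}(-1)\oplus E_{H_2}(-1)\subset E_\Sigma ,
$$
and these maps stay injective on a general plane. So the image in
Lemma\,\ref{lem:conic} has dimension at least $a_1+a_2$.
\end{proof}

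\subsection{Planes and double planes:}\label{ss:double}
Let $H$ be a plane, put $\gamma=\gamma_H(E)$, and let $l\ge1$. If $E_H$ is
semistable, then $H^0(F_H(-l))=0$. Otherwise let $s\in H^0(E_H(-c))$ be the
section giving \eqref{eq:HN}. Since $W$ is a local complete intersection,
$S^2\ci_W=\ci_W^2$. So multiplication by $s$ gives an exact sequence
\begin{equation}\label{eq:sym}
0\lr E_H(c+\ep)\overset{s}{\lr}F_H\lr\ci_W^2(-\gamma)\lr0 .
\end{equation}
Together with \eqref{eq:HN} this shows that
\begin{equation}\label{eq:plane}
H^0(F_H(-l))=H^0(\co_H(\gamma-l))\cdot s^2 .
\end{equation}
In either case $h^0(F_H(-l))=\frac12(\gamma-l)_+^2+O(n)$.

\begin{lem}\label{lem:double}
If $H$ is unstable and $l\ge1$, then
$h^0(F_{2H}(-l))\le h^0(E_{2H}(i))$, where $i=c+\ep-l$.
\end{lem}

\begin{proof}
For a vector bundle $V$ on $\PP^3$, let $\beta:H^0(V_H)\to H^1(V_H(-1))$ be the
boundary map of $0\to V_H(-1)\to V_{2H}\to V_H\to0$. Then
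\begin{equation}\label{eq:kerbeta}
h^0(V_{2H})=h^0(V_H(-1))+\dim\ker\beta .
\end{equation}
One computes $\beta$ by lifting a section locally and taking differences, so
$\beta$ satisfies the Leibniz rule. It vanishes on $H^0(\co_H(t))$ for all $t$.
Hence for $g\in H^0(\co_H(\gamma-l))$,
\begin{equation}\label{eq:leibniz}
\beta(gs^2)=2\,s\cdot\beta(gs).
\end{equation}
By \eqref{eq:sym}, the map $s:H^1(E_H(i-1))\to H^1(F_H(-l-1))$ is injective. So
$\beta(gs^2)=0$ implies $\beta(gs)=0$. By \eqref{eq:plane}, the rule
$gs^2\mapsto gs$ therefore embeds $\ker\beta$ for $V=F(-l)$ into $\ker\beta$
for $V=E(i)$. The same rule embeds $H^0(F_H(-l-1))$ into $H^0(E_H(i-1))$. Now
use \eqref{eq:kerbeta}.
\end{proof}

\subsection{Proof of Proposition\,\ref{prop:quadric}:}
Write $u=u(E)$ and
$$
B=\tfrac12(n-l)^2+(\tfrac n2-l)^2 .
$$
Since $n-l\ge n/3-O(1)$, we have
\begin{equation}\label{eq:slack}
\tfrac12(n-l)^2\ge\tfrac1{18}u^2-O(n).
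\end{equation}
So we may assume $H^0(F_\Sigma(-l))\ne0$. There are three cases.

\smallskip
\emph{Case 1: $\Sigma$ is integral.} Then $\Sigma$ is a smooth quadric or a
quadric cone, and it is normal. Its class group is freely generated by the
classes of its lines, and the effective classes are their nonnegative
combinations. For an effective class $A$ of degree $e$,
\begin{equation}\label{eq:quadric}
h^0(\co_\Sigma(A))\le(e/2+1)^2,\qquad
h^0(\co_\Sigma(A))-h^0(\co_\Sigma(A)(-1))=e+1 .
\end{equation}
One sees this by counting monomials on $\PP^1\times\PP^1$ and on $\PP(1,1,2)$.

Let $0\ne\varphi\in H^0(F_\Sigma(-l))$. Its trace is zero, and so is its
determinant, a section of $\co_\Sigma(-2l)$. So $\varphi$ is nilpotent of
generic rank one. Its kernel is a saturated reflexive subsheaf
$\co_\Sigma(A)\subset E_\Sigma$, and $\varphi$ is determined by the nonzero
section of $\co_\Sigma(2A)(\ep-l)$ which it induces. It follows that the class
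$A$ is effective and that $\co_\Sigma(A)$ destabilizes $E_\Sigma$. In
particular the kernel is the same for all $\varphi$.

Let $e=\deg A$. Then $e+\ep-l\ge0$, and
$h^0(F_\Sigma(-l))\le(e+\ep-l+1)^2$ by \eqref{eq:quadric}. By
\eqref{eq:quadric} again, the sections of $\co_\Sigma(A)$ restrict to a
subspace of $H^0(E_{\Sigma\cap\Pi})$ of dimension $e+1$. So
Lemma\,\ref{lem:conic} gives $e\le n/2+O(1)$. Thus
$h^0(F_\Sigma(-l))\le(\frac n2-l)^2+O(n)$, and \eqref{eq:slack} finishes this
case.

\smallskip
\emph{Case 2: $\Sigma=H_1\cup H_2$ with $H_1\ne H_2$.} The larger of the two
gaps is less than $n-u$. The smaller is at most $n/2+O(1)$ by
Lemma\,\ref{lem:twoplanes}. Since $F_\Sigma\subset F_{H_1}\oplus F_{H_2}$,
$$
h^0(F_\Sigma(-l))\le\tfrac12(n-u-l)_+^2+\tfrac12(\tfrac n2-l)^2+O(n).
$$
If $u\le n-l$, then $(n-u-l)^2\le(n-l)^2-u^2$, which suffices. Otherwise the
first term on the right is zero, and we use \eqref{eq:slack}.

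\smallskip
\emph{Case 3: $\Sigma=2H$.} Here $H$ is unstable and $l\le\gamma_H(E)$, as
$H^0(F_\Sigma(-l))\ne0$. Put $v=n-1-\gamma_H(E)$, so that $u\le v\le n-l$. The
integer $i$ of Lemma\,\ref{lem:double} is
$$
i=\tfrac12(n-v)-l+O(1).
$$
It is enough to prove $h^0(E_{2H}(i))\le B-v^2/4+O(n)$.

Suppose $i\le0$. Then $H^0(E(i))=0$, so
$h^0(E_{2H}(i))\le h^1(E(i-2))=d_E(2+\ep-i)$. By \eqref{eq:delta1} this is at
most
$$
\tfrac12(\tfrac n2+i)^2+O(n)=\tfrac12(n-l-\tfrac v2)^2+O(n)
\le\tfrac12(n-l)^2-\tfrac38v^2+O(n).
$$

Suppose $i>0$. The chain $E(-2)\subset E'(-1)\subset E'\subset E$ filters
$E_{2H}$ with quotients $\co_H(c-1)$, $E'_H$ and $\ci_W(b)$. Since $b+i=-l<0$,
$$
h^0(E_{2H}(i))\le h^0(\co_H(c+i-1))+h^0(E'_H(i)).
$$
For a general plane $\Pi$ the generic splitting type gives
$h^0(E'_\Pi(i))\le(i+1)(i+2)$. Hence, by Proposition\,\ref{prop:red},
\begin{align*}
h^0(E'_H(i))&\le h^0(E'(i))-h^0(E'(i-1))+h^1(E'(i-1))\\
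&\le h^0(E'_\Pi(i))+\tfrac12nv\ \le\ i^2+\tfrac12nv+O(n).
\end{align*}
As $c+i=n-1-v-l$, we conclude that
$$
h^0(E_{2H}(i))\le\tfrac12(n-v-l)^2+i^2+\tfrac12nv+O(n)
=B-2vi-\tfrac14v^2+O(n).
$$
This proves Proposition\,\ref{prop:quadric}, and with it
Theorem\,\ref{thm:tangent}.\qed

\section{The largest components}\label{s:largest}

We turn to Theorem\,\ref{thm:dim}. Put $k=\lceil n/2\rceil$, assume $n$ large,
and let $\Phi$ be the number which the theorem asserts to be $\dim M(-\ep,n)$.
Put
$$
q_0=n-2k+1-\ep .
$$
Thus $q_0=1$ in case (b), and $q_0=0$ in cases (a) and (c).

Families of sheaves will be counted as algebraic stacks, so that the dimension
of the automorphism group is subtracted from the number of moduli. A subvariety
$X$ of $M(-\ep,n)$ corresponds to a stack of dimension $\dim X-1$.

\subsection{The lower bound:}\label{ss:construct}
In cases (a) and (c), families of dimension $\Phi$ are known \cite{Ein}. We
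give one construction for all three cases, by reversing two reduction steps.

If $q_0=0$, let $K=\co\oplus\co(-\ep)$. If $q_0=1$, let $K$ be a null
correlation bundle. These are the stable bundles with $c_1=0$ and $c_2=1$, and
they have five moduli \cite[Ch.\,II,\,\S4.3]{OSS}. Let $H$ be a plane with
equation $x$. Let $\varphi:K\to\co_H(k)$ have image $\ci_Z(k)$ with $Z$ finite;
this holds for general $\varphi$. Put $E'=\ker\varphi$. Then $K(-1)\subset E'$,
the quotient is $\co_H(-k-\ep)$, and
$$
0\lr\ci_Z(k-1)\lr E'_H\lr\co_H(-k-\ep)\lr0
$$
is exact. Line bundles on $H$ have no $H^1$. So the inclusion
$\ci_Z(k-1)\subset\co_H(k-1)$ extends to $E'_H$, and
$$
\hom(E',\co_H(k-1))=1+\binom{2k+1+\ep}2 .
$$
Any such extension is surjective off $Z$. It becomes surjective everywhere
after we add a general map factoring through $\co_H(-k-\ep)$. Let
$\psi:E'\to\co_H(k-1)$ be any surjection, and define $E$ by $E(-1)=\ker\psi$.

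The sheaf $E$ is locally free. This is clear away from $Z$. Near a point of
$Z$, take a basis $e_1,e_2$ of $K$, and lift $\varphi(e_1),\varphi(e_2)$ to
functions $y,z$. Then $x,y,z$ is a regular sequence, and $E'$ is generated by
$xe_1$, $xe_2$ and $\kappa=ze_1-ye_2$. On $xK$ the map $\psi$ is a multiple of
$\varphi$, so $\psi(\kappa)$ is a unit. After rescaling we have
$\psi(\kappa)=1$, $\psi(xe_1)=\lambda y$ and $\psi(xe_2)=\lambda z$ for some
function $\lambda$. So $\ker\psi$ is generated by
$$
f_1=xe_1-\lambda y\kappa,\qquad f_2=xe_2-\lambda z\kappa,\qquad
x\kappa=zf_1-yf_2 .
$$
It has rank two and two generators, and is therefore free.

By construction $E'$ is the reduction of $E$ along $H$, and $K(-1)$ is the
reduction of $E'$. In both steps the integer $c$ of \eqref{eq:HN} is $k-1$. By
\eqref{eq:chern}, $c_1(E)=-\ep$ and $c_2(E)=n$. The quotients $E/E'$ and
$E'/K(-1)$ have no sections, so $H^0(E)=H^0(K(-1))=0$ and $E$ is stable.

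By Lemma\,\ref{lem:twoplanes}, $H$ is determined by $E$. So the data
$(K,H,[\varphi],[\psi])$, with $\varphi$ and $\psi$ taken up to scalars, are
recovered functorially from $E$. The bundles $E$ thus form an irreducible
constructible subset of $M(-\ep,n)$ of dimension
\begin{equation}\label{eq:count}
\dim\{(K,H)\}+\hom(K,\co_H(k))+\binom{2k+1+\ep}2 .
\end{equation}
In the three cases this is
\begin{align*}
\text{(a)}\quad&(-4+3)+(k+1)(k+2)+k(2k+1)=3k^2+4k+1,\\
\text{(b)}\quad&(4+3)+\bigl((k+1)(k+2)-1\bigr)+k(2k+1)=3k^2+4k+8,\\
\text{(c)}\quad&(-6+3)+(k+2)^2+(k+1)(2k+1)=3k^2+7k+2 .
\end{align*}
Hence $\dim M(-\ep,n)\ge\Phi$.

\subsection{Two reductions along one plane:}\label{ss:two}
Let $X$ be an irreducible component of $M(-\ep,n)$ with $\dim X\ge\Phi$, and
let $E$ be a general point of $X$. Then $h^1(\sEnd E)\ge\frac34n^2$, so
$u=u(E)=O(n^{1/2})$ by Theorem\,\ref{thm:tangent}. Let $H$ be a plane with
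$\gamma_H(E)=n-1-u$. It is unique by Lemma\,\ref{lem:twoplanes}. Let $c$, $E'$,
$G=E'(\ep)$ and $m$ be as in Proposition\,\ref{prop:red}. From $u\ge0$ we get
$c\le k-1$ and $m\ge n/2$.

\begin{lem}\label{lem:second}
$\gamma_H(E')\ge n-O(n^{3/4})$.
\end{lem}

\begin{proof}
Apply Proposition\,\ref{prop:growth} to $G$, with $\mu=m+1$, and let
$r=r_1(G)$. By Proposition\,\ref{prop:red},
$$
d_G(2)\ge d_G(3)=h^2(G(-1))\ge\binom m2-\frac{nu}2 .
$$
Comparison with \eqref{eq:delta1} gives $(m-r)^2\le nu+O(n)$. So
$r\ge m-O(n^{3/4})$. On the other hand $r_2(G)\le m/2+O(1)<r$. Hence the
nonzero space $D_r$ is annihilated by the equation of a plane $H_1$. By
\eqref{eq:pp} there is a nonzero map $G\to\co_{H_1}(1-r)$, and so
$\gamma_{H_1}(E')\ge2r-3$.

Suppose $H_1\ne H$. Then this map stays nonzero on $E(\ep-1)\subset G$, so
$\gamma_{H_1}(E)\ge2r-4$. That contradicts Lemma\,\ref{lem:twoplanes}.
\end{proof}

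Let $\ci_Z(c')$ be the destabilizing subsheaf of $E'_H$. By the second sequence
in \eqref{eq:red} it maps nontrivially to $\co_H(c)$, so $c'\le c$. Put
$$
j=(k-1-c)+(k-1-c').
$$
Both summands are nonnegative, and $j=O(n^{3/4})$ by Lemma\,\ref{lem:second}.
Let $K(-1)$ be the reduction of $E'$ along $H$. Then $K$ is reflexive, and by
\eqref{eq:chern}
$$
H^0(K(-1))=0,\qquad c_1(K)=-\ep,\qquad q:=c_2(K)=q_0+j .
$$

By \eqref{eq:red}, $E'$ is the kernel of a map $\varphi:K\to\co_H(c'+1)$, and
$E(-1)$ is the kernel of a surjection $\psi:E'\to\co_H(c)$. The second sequence
in \eqref{eq:red} also gives
$$
\hom(E',\co_H(c))\le1+\binom{2c+\ep+3}2 .
$$
Over a dense open subset of $X$ the integers $c,c'$ are constant, and the two
reductions can be performed in families. Let $\mathcal Y$ be the resulting
family of pairs $(K,H)$. The fibre over $(K,H)$ consists of subsheaves
$E(-1)\subset K$, each of which is determined by $[\varphi]$ and $[\psi]$.
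Therefore
\begin{equation}\label{eq:upper}
\dim X\le\dim\mathcal Y+\hom(K,\co_H(c'+1))+\binom{2c+\ep+3}2 .
\end{equation}

\begin{lem}\label{lem:jzero}
$j=0$.
\end{lem}

\begin{proof}
We estimate the first two terms in \eqref{eq:upper}. Let $\Pi$ be a general
plane. Since $K$ has generic splitting type $(0,-\ep)$, the numbers $h^0$ and
$h^2$ of $\sEnd K_\Pi$ are bounded. So $h^1(\sEnd K_\Pi)=O(q+1)$ by
Riemann--Roch. As $K$ has homological dimension at most one,
$\Ext^2(K,K(l))=0$ for $l\gg0$. Restriction to $\Pi$ and
Lemma\,\ref{lem:cast} give
$$
\ext^2(K,K)\le\sum_{l\ge1}h^1((\sEnd K_\Pi)(l))=O(q^2+1).
$$
By Riemann--Roch again,
$$
\dim\mathcal Y\le3+\ext^1(K,K)-\hom(K,K)=O(q^2+1).
$$

Next, $V=\sHom(K,\co_H)$ is a rank two bundle on $H$. Let $(p,\ep-p)$, with
$p\ge\ep-p$, be its generic splitting type. If $p\ge2$, then $V$ is not
semistable, by the Grauert--M\"ulich theorem, and its destabilizing subsheaf is
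$\co_H(p)$. This gives a nonzero map $K\to\co_H(-p)$, so $d_K(p+1)\ne0$ by
\eqref{eq:pp}. By Proposition\,\ref{prop:growth} we have $p\le q+O(1)$ in all
cases. Put $t=c'+1$, which exceeds $p$ for large $n$. Restricting successive
twists of $V$ to a general line, we get
$$
h^0(V(t))\le\binom{t+p+2}2+\binom{t+\ep-p+2}2
=t^2+(3+\ep)t+O(q^2+1).
$$

So \eqref{eq:upper} becomes
$$
\dim X\le(c'+1)^2+(3+\ep)(c'+1)+\binom{2c+\ep+3}2+O(j^2+1).
$$
For $c=c'=k-1$ the explicit terms add up to $\Phi+O(1)$. In the range
$c,c'\ge k/2$, lowering $c$ or $c'$ by one lowers their sum by at least $k$.
Hence
$$
\Phi\le\dim X\le\Phi-kj+O(j^2+1).
$$
Since $j=O(n^{3/4})$ and $n$ is large, this forces $j=0$.
\end{proof}

\subsection{Proof of Theorem\,\ref{thm:dim}:}
We now have $c=c'=k-1$ and $q=q_0$, so the right side of \eqref{eq:upper} has
the form \eqref{eq:count}.

Suppose $q_0=0$. Then $K$ is not stable, so it has a section. The zero curve of
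this section has degree $0$ and is empty. Hence $K\cong\co\oplus\co(-\ep)$, and
$E$ belongs to the irreducible family of subsection\,\ref{ss:construct}. So $X$
is the closure of that family. This proves (a) and (c), with the uniqueness
statement.

Suppose $q_0=1$, so that $c_1(K)=0$ and $c_2(K)=1$. Assume first that
$H^0(K)=0$. For a general plane $\Pi$ we have $h^1(K_\Pi(-1))=1$, so
$H^1(K_\Pi(l))=0$ for $l\ge0$ by Lemma\,\ref{lem:cast}. Thus $H^2(K)=0$, and
$c_3(K)/2=\chi(K)\le0$. So $K$ is locally free, and it is a null correlation
bundle. Then $E$ belongs to the family of subsection\,\ref{ss:construct}, and
$\dim X=\Phi$.

Assume finally that $H^0(K)\ne0$. Then there is an exact sequence
$$
0\lr\co\lr K\lr\ci_\Lambda\lr0
$$
with $\Lambda$ a line. Its class is a nonzero element of
$\Ext^1(\ci_\Lambda,\co)=H^0(\co_\Lambda(2))$. Let $T\subset\Lambda$ be the
zero scheme of this class. It has length two, it determines $K$, and
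$\sExt^1(K,\co)\cong\co_T$. The schemes $T$ form a family of dimension six. The
group $\operatorname{Aut}K$ has dimension at least two, because of the
endomorphism $K\to\ci_\Lambda\subset\co\to K$. So these sheaves $K$ form a
stack of dimension at most four.

Let $\ell\in\{0,1,2\}$ be the length of $T\cap H$. For fixed $T$, the planes
with a given value of $\ell$ form a family of dimension $3-\ell$. Hence
$\dim\mathcal Y\le7-\ell$. Since $K$ has homological dimension one,
$\sExt^1_H(K_H,\co_H)\cong\co_{T\cap H}$. By local duality on $H$, the quotient
$K_H^{\vee\vee}/K_H$ has length $\ell$. So $V=\sHom(K,\co_H)$ has $c_1=0$ and
$c_2=1-\ell$. These bundles $V$ form a bounded family which does not depend on
$k$. For large $k$ we therefore have
$$
\hom(K,\co_H(k))=\chi(V(k))=(k+1)(k+2)-1+\ell .
$$
Now \eqref{eq:upper} gives
$$
\dim X\le(7-\ell)+(k+1)(k+2)-1+\ell+k(2k+1)=3k^2+4k+8 .
$$
This proves (b).\qed

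\end{document}
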